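\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=27mm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Assume}[Theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{Rem}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\e{\mathrm e}\def\d{\mathrm d}\def\eps{\varepsilon}\def\1{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title[Infinite cycles in the interacting Bose gas]{Infinite Feynman cycles in the interacting Bose gas at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feynman proposed that a Bose gas condenses when the permutation in its Brownian representation develops infinite cycles. We prove that such cycles occur in the three-dimensional continuum gas in the thermodynamic limit. The result holds for every bounded repulsive pair potential of finite range that is bounded away from zero near the origin, for every positive chemical potential, and at all sufficiently low temperatures. Neither the density nor the interaction is assumed to be small, and an external potential is allowed. The cycles are macroscopic up to logarithmic factors, and the fraction of particles they carry tends to one as the temperature tends to zero. We then show that infinite cycles do not characterize Bose--Einstein condensation. At low temperature their density in the homogeneous gas is strictly larger than the condensate density. In a suitable periodic potential they coexist with exponential decay of the one-particle density matrix.
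\end{abstract}
\maketitle

\section{Introduction}

This article answers two questions about the interacting Bose gas that go back to Feynman \cite{F53}. The first concerns only a system of interacting Brownian bridges, which we now describe. The physical background is postponed to Section~\ref{sec:background}.

Let $\Lambda=(\R/L\Z)^3$, and let $\mathbb W^\beta_{x,y}$ be the unnormalized Brownian bridge measure on $\Lambda$, with generator $\Delta$ and duration $\beta$. Given a pair potential $v$ and a one-body potential $W$, the energy of $N$ paths is
\[
\mathscr H=\sum_{i=1}^N\int_0^\beta W(B^{(i)}_s)\,\d s+\sum_{i<j}\int_0^\beta v\big(|B^{(i)}_s-B^{(j)}_s|\big)\,\d s .
\]
The chemical potential $\mu$ is included in $W$, so the \emph{homogeneous gas} is the case $W\equiv-\mu$. The particle number $N$, a permutation $\sigma\in\mathfrak S_N$ and the paths are sampled from
\begin{equation}\label{eq:model}
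\P=\frac1Z\,\frac{\e^{-\mathscr H}}{N!}\prod_{i=1}^N\d x_i\,\mathbb W^\beta_{x_i,x_{\sigma(i)}}(\d B^{(i)}).
\end{equation}
By the Feynman--Kac formula \cite{G71}, $Z=\Tr\e^{-\beta H}$, where $H$ acts on the bosonic Fock space $\mathfrak F$ as $\sum_i(-\Delta_i+W(x_i))+\sum_{i<j}v(|x_i-x_j|)$. We write $\ip\cdot$ for the Gibbs state and $\gamma$ for its one-particle density matrix. Put
\[
\rho=L^{-3}\E N,\qquad \rho_0=L^{-3}\|\gamma\|,\qquad
\rho_{\le n}=L^{-3}\,\E\,\#\{i:\text{the cycle of $i$ has length}\le n\}.
\]
The gas has \emph{infinite cycles} if $\rho-\rho_{\le n}$ stays bounded away from zero as first $L\to\infty$ and then $n\to\infty$. It exhibits \emph{Bose--Einstein condensation} (BEC) if $\rho_0$ stays bounded away from zero \cite{PO56}.

The first question is whether the interacting gas has infinite cycles at low temperature. We show in Theorem~\ref{thm1} that it does, at any coupling strength. The second question is whether infinite cycles and BEC are the same phenomenon, as they are for the ideal gas. We show in Theorem~\ref{thm2} that they are not.

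\section{Main results}

\subsection{Infinite cycles at low temperature}

\begin{Assume}\label{ass}
There are positive constants $c_0,C_0,r_0,\ell_0$, independent of $L$ and $\beta$, with the following properties.
\begin{itemize}
\item The function $v$ is measurable, and $c_0\1_{[0,c_0]}\le v\le C_0\1_{[0,r_0]}$.
\item The function $W$ is measurable and $|W|\le C_0$. In every cube of side $\ell_0$, the lowest Dirichlet eigenvalue of $-\Delta+W$ is at most $-c_0$.
\end{itemize}
\end{Assume}

For the homogeneous gas the second condition just says that $\mu>0$. For $\mu<0$ there are no infinite cycles, by comparison with the ideal gas.

\begin{Theorem}\label{thm1}
Under Assumption~\ref{ass} there are constants $\beta_0,C$, and an absolute constant $\alpha$, such that for every $\beta\ge\beta_0$,
\[
\liminf_{L\to\infty}\rho\ge\frac1C,\qquad\qquad
\limsup_{L\to\infty}\ \rho_{\le L^3/(\log L)^\alpha}\ \le\ \frac{C}{(\log\beta)^{2/5}}.
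\]
In particular the gas has infinite cycles for all large $\beta$, and the fraction of particles in them tends to one as $\beta\to\infty$.
\end{Theorem}

\subsection{Infinite cycles without condensation}

\begin{Theorem}\label{thm2}
\textup{(a)} For the homogeneous gas under Assumption~\ref{ass} there is $c>0$ such that $\rho_0\le\rho-c$ for all large $\beta$ and $L$. Hence, at low temperature, the density of infinite cycles is strictly larger than the condensate density.

\textup{(b)} There are a pair potential $v$ and a $10\Z^3$-periodic potential $W$, satisfying Assumption~\ref{ass}, such that for all large $\beta$ and all large $L\in10\mathbb N$,
\[
\|\1_Q\,\gamma\,\1_{Q'}\|\le C\e^{-c\dist(Q,Q')}\qquad\text{for all unit cubes }Q,Q'.
\]
Hence, at low temperature, this gas has infinite cycles and no BEC.
\end{Theorem}

\section{Background and motivation}\label{sec:background}

\subsection{Interacting Brownian motions and the Bose gas}
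Adams, Mukherjee and Vogel \cite{AMV} study trapped Brownian motions that repel each other through their occupation measures. They prove that the large-system and zero-temperature limits commute and lead to the Gross--Pitaevskii formula. They single out the model with equal-time interaction, with the large-system limit taken at fixed temperature, as the important open case. They also point to the link between long loops and BEC. The measure \eqref{eq:model} has this interaction, together with Bose symmetrization, and we take the limits in this order without rescaling $v$.

For the ideal gas, the density of infinite cycles equals the condensate density \cite{S93}, and the long cycles converge to random interlacements \cite{V}. For the interacting gas, the loop representation underlies the variational formulas of \cite{ACK11,K26} and the Gibbs measures of \cite{BDM}. Whether infinite paths actually appear is left open in these works, and \cite{K26} conjectures that their particles are directly related to, or even equal to, those of the condensate.

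\subsection{Physical relevance of Theorems \ref{thm1} and \ref{thm2}}
At strong coupling nothing is known in general about the low-temperature phase, which may be a superfluid, a crystal or an insulator. Theorem~\ref{thm1} does not need this information. It uses only that neighbouring particles exchange places at a positive rate in imaginary time. Such exchanges create long cycles without transporting mass. Ueltschi \cite{U01} suggested that for this reason insulating lattice bosons should have infinite cycles at low temperature; see also \cite{U06}. Theorem~\ref{thm2}(b) confirms this in the continuum.

\subsection{Relevant remarks and existing literature}

\begin{Rem}[Closest results]
Quitmann and Taggi \cite{QT23} proved the occurrence of macroscopic loops for a modified lattice Bose gas, using reflection positivity. Elboim and Sly \cite{ES} proved the existence of infinite cycles for the interchange process on $\Z^d$, $d\ge5$. The preprint \cite{S23} announces macroscopic cycles at high density for nonnegative potentials of positive type, and \cite{O26} proves BEC for dilute hard spheres at low temperature. We use none of these results. Absence of BEC in Mott phases is known for lattice models \cite{U01}; the point of Theorem~\ref{thm2}(b) is its combination with Theorem~\ref{thm1}.
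\end{Rem}

\begin{Rem}[Scope]
We work in the grand canonical ensemble and do not treat hard cores. We do not remove the factor $(\log L)^\alpha$ or identify the law of the cycle lengths. Our $\beta_0$ is far from optimal.
\end{Rem}

\begin{Rem}[Methods]
The determinant identity in Lemma~\ref{lem:switch}(i) is the exterior-power identity behind the work of Alon and Kozma \cite{AK13}. Lemma~\ref{lem:switch}(ii) extends a negative dependence property of symmetric exclusion \cite{BBL09} to a conditioned system. Combining an exact identity with an induction on scales is in the spirit of \cite{DSZ10}, and the dyadic trees are as in \cite{R15}. The general scheme of pinning points, revealing the cycles that avoid them and testing on sparse sets has, to our recollection, been used for the quantum Heisenberg ferromagnet. We cannot supply a reference and claim no credit for it. Section~\ref{sec:gibbs} uses an energy--entropy inequality, H\"older's inequality in the time direction, and Davies' exponential weights \cite{D89}.
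\end{Rem}

\section{Proof of Theorem \ref{thm1}}

We first give an outline. After conditioning on a suitable environment, the permutation is a product of independent transpositions. We pin all particles in a cube of polylogarithmic size and let $D$ be the union of the cycles that avoid the pins. If $D$ is not small, then somewhere it borders a region that is well connected to the pins. We mark points of $D$ along this border and reveal the cycles that avoid both pins and marks. The probability that all marks lie in $D$ is then bounded by return probabilities of a Markov chain, and these are small by transience.

Constants $c,C$ depend only on those in Assumption~\ref{ass}. Throughout, $\beta$ is large and $L$ is large depending on $\beta$. The notation $o(1)$ refers to $\beta\to\infty$.

\subsection{Products of independent transpositions}

Consider a fixed permutation of a finite set $X$, composed with finitely many independent factors, each of which equals either a given transposition or the identity. We call a random permutation $\pi$ \emph{switched} if its law is a limit of such laws. The interchange process is an example.

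Put $\Pi(x,y)=\1\{\pi x=y\}$ and $P=\E\Pi$. The matrix $P$ is doubly stochastic, and we refer to the Markov chain it defines as \emph{the chain}. Let
\[
\mathcal E(h)=\ip{h,(1-P)h}=\tfrac12\sum_{x,y}P(x,y)(h(x)-h(y))^2,\qquad
Z_A=\P(\text{every cycle meets }A).
\]

\begin{Lemma}\label{lem:switch}
Let $\pi$ be switched and $S\subset A\subset X$. For $x\in S$, let $q_x$ be the probability that the first return of the chain from $x$ to $A$ is in $S$. Let $h(y)$ be the probability that the chain from $y$ visits $A$ and does so first in $S$, time zero included.
\begin{enumerate}
\item[(i)] $Z_A=\det(1-P)_{X\setminus A}$.
\item[(ii)] $\P(\text{every cycle meets $A$, and none meets both $S$ and $A\setminus S$})\le Z_A\prod_{x\in S}q_x$.
\item[(iii)] $\mathcal E(h)=\sum_{x\in S}(1-q_x)$. If $S=\{x\}$, then $Z_{A\setminus\{x\}}=Z_A\,\mathcal E(h)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose first that $\Pi=\prod_{e=1}^r(1-\omega_eu_eu_e^\top)\,\Sigma$. Here $\Sigma$ is a fixed permutation matrix, each $u_e$ is a difference of two basis vectors, and the $\omega_e$ are independent Bernoulli variables with means $p_e$. Then $P=P_1\cdots P_r\Sigma$ with $P_e=1-p_eu_eu_e^\top$. Let $\chi$ be the projection onto the coordinates in $X\setminus A$. For $0<t<1$ and $x\in S$ put
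\[
d_t=\det(1-t\Pi\chi)=\prod_{\text{cycles }\mathfrak c\text{ avoiding }A}(1-t^{|\mathfrak c|}),\qquad
Y_x=\big((1-t\Pi\chi)^{-1}\Pi\1_S\big)(x).
\]
For any fixed matrix $\Xi$, the function $\det(1-\Pi\Xi)$ is affine in each $\omega_e$, because $\omega_e$ enters through a rank-one term. Its mean is therefore $\det(1-P\Xi)$. Both $d_t$ and $d_t(1+Y_x)=\det(1-t\Pi\chi+\Pi\1_S\delta_x^\top)$ have this form. Writing $\E_t[\cdot]=\E[d_t\,\cdot]/\E d_t$, we obtain
\begin{equation}\label{eq:affine}
\E d_t=\det(1-tP\chi),\qquad y_x:=\E_tY_x=g_xP\1_S,\qquad g_x=\delta_x^\top(1-tP\chi)^{-1}.
\end{equation}

We claim that
\begin{equation}\label{eq:negdep}
\Phi(p):=\E_t\prod_{x\in S}Y_x-\prod_{x\in S}y_x\le0 .
\end{equation}
Differentiating \eqref{eq:affine} gives $\partial y_x/\partial p_e=c_e\,a_e(x)$, where $a_e(x)=g_xP_1\cdots P_{e-1}u_e$ and $c_e$ does not depend on $x$. Since $P_eP_e^\top=1-2p_e(1-p_e)u_eu_e^\top$, telescoping gives
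\[
\sum_e2p_e(1-p_e)\,a_e(x)a_e(x')=g_x\cdot g_{x'}-g_xP\cdot g_{x'}P.
\]
The vectors $g_x=\delta_x^\top+tg_xP\chi$ are nonnegative. For distinct $x,x'\in S$ we thus have $g_x\cdot g_{x'}=t^2g_xP\chi\cdot g_{x'}P\chi$, so the right side above is nonpositive. Consequently, unless $p$ is a corner of $[0,1]^r$, there is $e$ with $0<p_e<1$ and
\begin{equation}\label{eq:direction}
\sum_{x\ne x'}a_e(x)a_e(x')\prod_{x''\ne x,x'}y_{x''}\le0 .
\end{equation}
Vary only this $p_e$, and use $s=\E_t\omega_e$ as the parameter. All expectations $\E_t[\cdot]$ are affine in $s$, so $\partial_s^2\Phi\ge0$ at $p$ by \eqref{eq:direction}. For $\eps>0$, the function $\Phi+\eps\sum_{e'}(\E_t\omega_{e'})^2$ therefore has second derivative at least $2\eps$ at $p$. Its maximum over $[0,1]^r$ must be at a corner, where $\Phi=0$. Letting $\eps\to0$ proves \eqref{eq:negdep}.

Both \eqref{eq:affine} and \eqref{eq:negdep} pass to limits in law. Letting $t\uparrow1$ then gives (i) and (ii). The function $h$ is harmonic off $A$ and $Ph=q$ on $S$, which gives the first part of (iii). The second part follows from (i) and the Schur complement formula; it is trivial if $Z_A=0$.
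\end{proof}

\subsection{A multi-scale construction}\label{sec:scales}

Let $K$ be a large absolute constant divisible by $8$. Consider a three-dimensional discrete torus whose side is a large multiple of $K^n$, and a set $O$ of sites. Adjacency means sharing a face, and distances are in the supremum norm. We use the nested partitions into \emph{$i$-cubes} of side $K^i$, $0\le i\le n$. For an $i$-cube $I$, let $3I$ be the concentric cube of side $3K^i$.

A site is \emph{bad} if it lies in $O$. An $i$-cube, $i\ge1$, is bad if at least $K^2/1000$ of its $K^3$ children are bad. All other cubes are \emph{good}.

Let $I,I'$ be good $i$-cubes, equal or adjacent. Choose independent uniform children $y$ of $I$ and $y'$ of $I'$, and join them by changing one coordinate at a time. This \emph{random path} has length at most $4K$ and meets any given child with probability at most $3K^{-2}$. So it meets a bad child with probability at most $0.006$. Taking $I'=I$, we see that one component of the good children of $I$ contains at least $99\%$ of all children. We call it the \emph{core} of $I$. Let $\Gamma(I)$ be the component of good $(i-1)$-cubes in $3I$ that contains the core.

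Given a family $\mathcal R_n$ of good $n$-cubes, define $\mathcal R_{i-1}=\bigcup_{I\in\mathcal R_i}\Gamma(I)$ and $\Omega=\mathcal R_0$. The cubes in these families are called \emph{reached}. An \emph{$i$-contact} is a reached $i$-cube adjacent to a bad one. The set $\Omega$ grows if $O$ shrinks and $\mathcal R_n$ grows. It contains every reached cube that is disjoint from $O$.

For $f:\Omega\to\R$, let $\mathcal D(f;A)$ be the sum of $(f(z)-f(z'))^2$ over adjacent pairs in $A\cap\Omega$. Let $\mathbb B(z,r)$ be the ball of radius $r$ about $z$.

\begin{Lemma}\label{lem:geo}
\textup{(a)} To each reached cube $I$ one can assign a value $f_I$ taken by $f$ in $I$, so that $(f_I-f_{I'})^2\le8^{-i}\mathcal D(f;I\cup I')$ for adjacent reached $i$-cubes. Moreover, for each $z\in\Omega$ there is $I\in\mathcal R_n$ with
\[
(f(z)-f_I)^2\le C\sum_{i\le n}4^{-i}\,\mathcal D\big(f;\mathbb B(z,4K^i)\big).
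\]
\textup{(b)} If $z\notin\Omega$ lies in a cube of $\mathcal R_n$, then for some $i<n$ there is an $i$-contact within distance $3K^{i+1}$ of $z$.

\textup{(c)} Within distance $2K^i$ of an $i$-contact there are at least $K^{1.3i}$ $0$-contacts.

\textup{(d)} To each $i$-cube $I$ belongs a deterministic list of at most $C^{2^i}$ sets, called \emph{trees}. A tree has $2^i$ sites, at mutual distance at least $25$, and at most $2^s$ of them lie in any ball of radius $10K^s$. If $I$ is a contact, some tree consists of $0$-contacts. If $I$ is bad, some tree is contained in $O$.
\end{Lemma}

\begin{proof}
(a) Define $f_I$ recursively as the lower median of $f_y$ over the core of $I$. Suppose $f_I\ge f_{I'}$. With probability at least $0.49^2-0.006>1/5$, the random path stays in the two cores and $f_y-f_{y'}\ge f_I-f_{I'}$. By Cauchy--Schwarz along the path, $(f_I-f_{I'})^2$ is at most $60/K$ times the sum of $(f_y-f_{y'})^2$ over adjacent cubes of the cores. Induction gives the first claim with the constant $(360/K)^i\le8^{-i}$.

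For $z\in\Omega$ there are reached cubes $I_0=\{z\},I_1,\dots,I_n$ with $I_{i-1}\in\Gamma(I_i)$. As $\Gamma(I_i)$ is connected, $(f_{I_{i-1}}-f_{I_i})^2\le C8^{-i}\mathcal D(f;3I_i)$. Since $3I_i\subset\mathbb B(z,4K^i)$, the second claim follows by Cauchy--Schwarz.

(b) Let $I$ be the smallest reached cube containing $z$. Then $\Gamma(I)$ is not all of $3I$, so it contains a contact.

(c), (d) If $I$ is an $i$-contact, both $\Gamma(I)$ and its complement in $3I$ contain at least $K^2/1000$ cubes. By the edge-isoperimetric inequality in a box \cite{BL91}, $\Gamma(I)$ contains at least $cK^{4/3}$ contacts, with $c$ absolute. For large $K$ we can choose $K^{1.3}$ of them at mutual distance at least $30K^{i-1}$. Now iterate. The descendants of an $s$-cube stay within distance $2K^s$ of it, which gives (c). Keeping only two cubes at each step gives (d), with at most $(27K^3)^{2^{i+1}}$ possible outcomes. The same applies to bad cubes, since a bad cube has two well-separated bad children.
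\end{proof}

We also use that effective resistances are bounded in three dimensions. That is, if $A$ is a lattice box whose side lengths have ratio at most $2$, then
\begin{equation}\label{eq:res}
(f(z)-f(z'))^2\le C\sum_{y\sim y'\text{ in }A}(f(y)-f(y'))^2,\qquad z,z'\in A.
\end{equation}

\subsection{Estimates on the Gibbs measure}\label{sec:gibbs}

Let $N_A$ be the number of particles in $A$, and let $N(\varphi)=\sum_i\varphi(x_i)$. The estimates of this subsection hold for all $L$ larger than a constant.

\begin{Lemma}\label{lem:density}
Let $\beta\ge1$, and let $\ip\cdot'$ be the Gibbs state with a bounded potential $W'$ in place of $W$.
\begin{enumerate}
\item[(i)] For unit cubes $Q$, $\ip{N_Q}'\le C$, where $C$ depends only on $v$ and a lower bound for $W'$.
\item[(ii)] If $W'\le W+c_0/2$, then $\ip{N_Q}'\ge c$ for all cubes $Q$ of side $\ell_0+2r_0$.
\end{enumerate}
\end{Lemma}

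\begin{proof}
(i) Let $0\le\chi\le1$ be smooth, equal to one on $Q$, and supported in the concentric cube of side $2$. Let $e_\xi$ be the orthonormal plane waves of that cube, $a_\xi=a(\chi e_\xi)$ and $n_\xi=\ip{a_\xi^*a_\xi}'$. Jensen's inequality in an eigenbasis of the Hamiltonian $H'$ gives
\[
n_\xi+1\ge\ip{a_\xi a_\xi^*}'\ge n_\xi\exp\big(-\beta\ip{a_\xi^*[H',a_\xi]}'/n_\xi\big).
\]
Hence $-\ip{a_\xi^*[H',a_\xi]}'\le n_\xi\log(1+1/n_\xi)\le|\xi|^2n_\xi+C\e^{-|\xi|^2/2}$. The sum over $\xi$ of the left side equals
\[
\sum_\xi|\xi|^2n_\xi+\Big\langle N(\chi^2W'-|\nabla\chi|^2)+\sum_{i\ne j}\chi(x_i)^2v(|x_i-x_j|)\Big\rangle' .
\]
The last sum is at least $cN_Q^2-CN_Q$. So the finite number $s=\sup_Q\ip{N_Q}'$ satisfies $cs^2\le Cs+C$.

(ii) Let $Q_0\subset Q$ be the concentric cube of side $\ell_0$. A loop in $Q_0$ has interaction energy at most $C_0\int_0^\beta N_Q(s)\,\d s$ with the other paths. By Jensen's inequality, the expected number of one-particle cycles contained in $Q_0$ is at least $\exp(\beta c_0/2-\beta C_0\ip{N_Q}')$. This number is at most $\ip{N_Q}'$. Hence $\ip{N_Q}'\ge\min\{1,c_0/(2C_0)\}$.
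\end{proof}

Part (ii) gives the lower bound on $\rho$ in Theorem~\ref{thm1}. Differentiating the logarithm of the trace in a coupling constant, we also obtain
\begin{equation}\label{eq:pressure}
\Tr\e^{-\beta(H-N(\varphi))}\le Z\e^{C\beta n},\qquad
\Tr\e^{-\beta(H+c_0N_{A'}/2)}\le Z\e^{-c\beta|A'|}.
\end{equation}
Here $0\le\varphi\le C\e^{-\dist(\cdot,A)}$ for a union $A$ of $n$ unit cubes, and $A'$ is a disjoint union of cubes of side at least $\ell_0+2r_0$.

Divide $[0,\beta]$ into $J\ge2$ \emph{slabs} of duration $\tau=\beta/J\ge1$. A \emph{leg} is the restriction of a path to a slab. Let $\Phi_j$ be a nonnegative symmetric functional of the legs in slab $j$, and let $\mathsf T_j$ be $\e^{-\tau H}$ with $\Phi_j$ inserted in its Feynman--Kac kernel. H\"older's inequality for Schatten norms gives
\begin{equation}\label{eq:holder}
\E\prod_j\Phi_j=Z^{-1}\Tr\prod_j\mathsf T_j\le\prod_jZ^{-1/J}\|\mathsf T_j\|_J .
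\end{equation}
In the last expression each $\mathsf T_j$ may be replaced by an operator with a pointwise larger kernel.

If $F_s$ is a real symmetric Lipschitz function of the configuration and of $s$, with $\partial_sF_s+|\nabla F_s|^2\le V$, then
\begin{equation}\label{eq:davies}
\|\e^{F_\tau}\e^{-\tau H}\e^{-F_0}\|_J\le\|\e^{-\tau(H-V)}\|_J .
\end{equation}
Indeed, $\psi_s=\e^{F_s}\e^{-sH}\e^{-F_0}\psi$ satisfies $\frac12\partial_s\|\psi_s\|^2\le-\ip{\psi_s,(H-V)\psi_s}$. Apply this on all exterior powers of a sector of fixed particle number. It shows that the singular values on the left are weakly log-majorized by those on the right, which implies \eqref{eq:davies}. The same proof applies in the presence of distinguishable particles and Dirichlet conditions.

Let $|\omega|$ be the volume of the unit neighbourhood of a leg $\omega$, so that $|\omega|\ge\max\{1,\diam\omega\}$. The Wiener sausage has all exponential moments. Splitting the bridge at its midpoint and using Cauchy--Schwarz, we get
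\begin{equation}\label{eq:sausage}
\sup_{x,y}\int\e^{\lambda|\omega|}\,\mathbb W^\tau_{x,y}(\d\omega)\le C(\lambda,\tau).
\end{equation}

\begin{Lemma}\label{lem:legs}
Let $A$ be a union of $n$ unit cubes. Let $g\ge0$ vanish on legs that avoid $A$, and suppose
\begin{equation}\label{eq:smallg}
\sup_{x,y}\int g(\omega)\,\e^{3|\omega|-\int W(\omega_s)\d s}\,\mathbb W^\tau_{x,y}(\d\omega)\le\tfrac1{200}.
\end{equation}
Then the operator belonging to $\Phi=\prod_\omega(1+g(\omega))$ has a kernel majorant of Schatten $J$-norm at most $\e^{C\tau n}Z^{1/J}$. Here $C$ depends only on $v$ and a lower bound for $W$.
\end{Lemma}

\begin{proof}
Put $\kappa=\e^{-\dist(\cdot,A)}$ and $G(x,y)=\int g\,\e^{-\int W}\d\mathbb W^\tau_{x,y}$. Then $G(x,y)\le\kappa(x)\kappa(y)\e^{-|x-y|}/200$. Expand the product, and drop all interactions of the legs that carry a factor $g$. Since $v\ge0$, this gives the majorant
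\[
\mathcal I^*\big(\mathrm S(G')\otimes\e^F\e^{-\tau H}\e^F\big)\mathcal I,\qquad F=\tfrac12N(\log(1+\kappa)).
\]
Here $\mathrm S$ denotes multiplicative second quantization, $G'=(1+1/\kappa)^{1/2}G(1+1/\kappa)^{1/2}$, and $\mathcal I:\mathfrak F\to\mathfrak F\otimes\mathfrak F$ is the second quantization of the isometry $\psi\mapsto(1+\kappa)^{-1/2}(\sqrt\kappa\,\psi\oplus\psi)$.

The operator $G'$ has norm at most $1/2$ and squared Hilbert--Schmidt norm at most $Cn$. So $\|\mathrm S(G')\|_J\le\det(1-G'^*G')^{-1/2}\le\e^{Cn}$. For the second factor use \eqref{eq:davies} with $F_s=(2s/\tau-1)F$ and $V=2N(\kappa)$, followed by \eqref{eq:pressure}.
\end{proof}

For the rest of this section $J$ is the largest multiple of $512$ not exceeding $\beta$, so $\tau\le2$. By \eqref{eq:sausage} we may take $g=c\,\e^{|\omega|}$ on legs that meet $A$. Thus, if each $A_j$ is a union of $n_j$ unit cubes,
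\begin{equation}\label{eq:moment}
\E\exp\Big(c\sum_j\ \sum_{\omega\text{ in slab }j\text{ meeting }A_j}|\omega|\Big)\le\exp\Big(C\sum_jn_j\Big).
\end{equation}

\subsection{Blocks and regular cells}

Fix integers $k,M,m,n_1,n_2$ by
\begin{gather*}
k=1000,\qquad M=\lceil\beta^{0.01}\rceil,\qquad m=\lceil\log^2\beta\rceil,\\
\beta^{0.53}\le K^{n_1}<K\beta^{0.53},\qquad\log L\le2^{n_2}<2\log L .
\end{gather*}
Choose $\ell$ between $(\log\beta)^{2/5}$ and $2(\log\beta)^{2/5}$ such that $L/\ell$ is a multiple of $mK^{n_1+n_2}$. The purpose of this choice is that $\e^{C\ell^2}=\beta^{o(1)}$, while $\e^{-c\ell^3}$ is smaller than any power of $1/\beta$.

Partition $\Lambda$ into \emph{tiles} of side $\ell$. Group them into cubic \emph{patches} of $K^{3n_1}$ tiles, and group these into cubic \emph{cells} of $m^3$ patches. Let $Q_z(s)$ be the open cube of side $s\ell$ concentric with the tile $z$. Group the slabs into \emph{rounds} of $512$, and assign the slabs of a round to the $8^3$ residue classes of tiles modulo $8$.

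For a tile $z$ and a round $t$, the \emph{block} $(z,t)$ lives in the slab of round $t$ assigned to $z$. Its \emph{members} are the legs of this slab that stay in $Q_z(7)$ and have both endpoints in $Q_z(5)$. Their endpoints are the \emph{entries} and \emph{exits} of the block. The block is \emph{active} if at most $C_1\ell^3$ legs of its slab meet $Q_z(8)$. The large constant $C_1$ is fixed in Lemma~\ref{lem:regular}.

Let $X$ be the set of space-time positions of the particles at the slab boundaries, with time taken modulo $\beta$. The legs define a permutation $\pi$ of $X$, whose cycles correspond to those of $\sigma$. A \emph{trajectory} is a concatenation of successive legs.

\begin{Lemma}\label{lem:env}
There are $p=\e^{-C\ell^2}$ and, on an enlarged probability space, a $\sigma$-field $\mathcal F$ with the following property. It determines $X$, the entries and exits of all blocks, and which blocks are active. Given $\mathcal F$, $\pi$ is obtained by running independent interchange processes on the entries of the active blocks, and then applying a fixed permutation. Each process runs for time $p$, with rate one for every pair.
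\end{Lemma}

\begin{proof}
Condition on $X$ and on all legs that are not members of a block. This determines the entries, the exits and the active blocks. Members of different blocks do not interact, so the blocks are conditionally independent. In an active block, let $\lambda$ be the conditional law of the bijection from entries to exits.

Fix all other legs, and consider the total weight of the possible members with given endpoints $x,y$. It is at most $C$. For a lower bound, let $\zeta_u$ be the straight path from $x$ to $y$ plus $u\sin(\pi s/\tau)$, with $u$ uniform in the ball of radius $\ell/2$. The total time that the other legs spend within distance $r_0+1$ of $\zeta_u$ has mean at most
\[
C\ell^3\int_0^\tau\min\big\{1,(\ell\sin(\pi s/\tau))^{-3}\big\}\,\d s\le C\ell^2 .
\]
Choose $u$ for which this time is at most its mean. By the Cameron--Martin formula, the tube of radius one about $\zeta_u$ has bridge measure at least $\e^{-C\ell^2}$. So the total weight is at least $\e^{-C\ell^2}$.

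Applying this to two legs shows that a transposition changes $\lambda$ by a factor of at most $\e^{C\ell^2}$. Let $\mathcal L$ be the generator of the interchange process. Then $|\mathcal L^n\lambda|\le\e^{C\ell^2n}\lambda$ for all $n$. Hence $\lambda'=\e^{-p\mathcal L}\lambda$ is a probability measure if $p=\e^{-C'\ell^2}$ with $C'$ large. Since $\lambda=\e^{p\mathcal L}\lambda'$, the bijection is an interchange process followed by an independent sample from $\lambda'$. We add these samples, and the bijections of the inactive blocks, to the conditioning.
\end{proof}

Call a leg \emph{fast} if its diameter is at least $\ell/1024$. A cell is \emph{regular} if each of its tiles $z$ has the following properties.
\begin{enumerate}
\item[(R1)] In each slab, the sum of $1+\diam\omega$ over the legs meeting $Q_z(8)$ is at most $C_1\ell^3$.
\item[(R2)] In each slab, at least $c_1\ell^3$ legs meet $z$.
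\item[(R3)] No trajectory that is in $z$ at the start of a round has a fast leg in each of the next $\lceil\ell^2\rceil$ rounds.
\item[(R4)] If $x\in X$ lies in $z$, then $\pi^nx$ is within spatial distance $\beta^{0.51}$ of $x$ for $0\le n\le J$.
\end{enumerate}
All blocks of a regular cell are active. A trajectory that meets $z$ and has no fast leg in the round stays in $Q_z(2)$ during that round. By (R1), at most $C\ell^2$ of the trajectories meeting $z$ in the first slab have a fast leg in the round. By (R2), therefore,
\begin{equation}\label{eq:shared}
\text{at least $k$ trajectories of round $t$ traverse both $(z,t)$ and $(z',t)$,}
\end{equation}
staying in $Q_z(2)$, whenever $z$ is in a regular cell and $z'$ is adjacent to $z$.

\begin{Lemma}\label{lem:regular}
For suitable $C_1$ and $c_1$, any $n$ cells at mutual distance at least $10$ cells are all irregular with probability at most $\beta^{-n}$.
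\end{Lemma}

\begin{proof}
We distinguish four types of failure. Type 1 means that (R1) fails in the cell or in one of the $26$ surrounding cells. Types 2, 3 and 4 mean that there is no failure of type 1 and that (R2), (R3) or (R4) fails. At least $n/4$ of the cells have the same type. The place and time of a failure can be specified in $\beta^C$ ways. So it suffices to bound the probability of $r$ specified failures of one type by $\e^{-c\ell^3r}$.

\emph{Type 1.} Condition (R1) still fails if diameters are truncated at $\sqrt\beta$. The $\sqrt\beta$-neighbourhoods of the $r$ cubes are disjoint. So for each leg $\omega$, the sum of $1+\min\{\diam\omega,\sqrt\beta\}$ over the cubes it meets is at most $C|\omega|$. The bound follows from \eqref{eq:moment} if $C_1$ is large.

\emph{Type 2.} The time integral of $N_z$ over each specified slab is at most $2c_1\ell^3$. The bound follows from \eqref{eq:holder} and the second part of \eqref{eq:pressure} if $c_1$ is small.

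\emph{Type 3.} By (R1) the $r$ trajectories stay far apart. For each of them specify, from a fixed covering, unit cubes with centres $a_i$ that contain it at the $O(\ell^2)$ slab boundaries. Its legs satisfy $\sum_i|\omega_i|\ge c\ell^3+c\sum_i|a_{i+1}-a_i|$. Applying \eqref{eq:moment} and summing over the $a_i$ gives $\e^{(C\ell^2-c\ell^3)r}$.

\emph{Type 4.} Stop each trajectory when it first violates (R4), and cut it at time zero if necessary. We obtain a piece, between slab boundaries $0\le s<s'\le\beta$, along which one coordinate changes by at least $\beta^{0.51}/4$. By (R1) the piece stays in a cube $Q$ of side $5\beta^{0.51}$, and $N_Q\le\beta^2$ at times $s$ and $s'$. Specify $Q,s,s'$, the coordinate and its sign. The $r$ cubes are disjoint.

We count such pieces by tagging the particle. At time $s$ insert into the trace the map
\[
\mathfrak F\to L^2(Q)\otimes\mathfrak F,\qquad\psi\mapsto\big(a_x\1_{\{N_Q\le\beta^2\}}\psi\big)_{x\in Q},
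\]
which has norm at most $\beta$, and at time $s'$ insert its adjoint. In slab $j$ the evolution is then $\e^{-\tau H_j}$, where $H_j$ includes the currently tagged particles as distinguishable particles with Dirichlet conditions in their cubes.

The ratio $\Tr\e^{-\beta H_j}/Z$ is the expected product, over these cubes, of the number of one-particle cycles in $Q$. It is at most $\E\prod_QN_Q\le\beta^{Cr}$, by \eqref{eq:moment} and Jensen's inequality. Now weight each tagged displacement by $\e^{\pm\theta(\cdot)}$, and apply H\"older's inequality and \eqref{eq:davies}. The probability is at most
\[
\big(\beta^C\exp(\theta^2\beta-\theta\beta^{0.51}/4)\big)^r .
\]
The choice $\theta=\beta^{-0.49}/8$ gives $\exp(-c\beta^{0.02}r)$.
\end{proof}

\subsection{Contacts are unlikely}

Let $I_0$ be the $n_2$-cube of cells at a corner of a fundamental domain. The set $B$ of \emph{pins} consists of all points of $X$ within distance $3\ell$ of $I_0$. For $A\subset X$, let $D_A$ be the union of the cycles avoiding $A$, and put $D=D_B$. A block is an \emph{obstacle} for a set $\Theta\subset X$ if at least $k$ of its entries lie in $\Theta$.

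We apply Section~\ref{sec:scales} to the torus of cells, with $n=n_2$. A cell is bad if it is irregular or if it contains, in some round, an obstacle for $D$. To define $\mathcal R_{n_2}$, start from $I_0$ and exhaust the fundamental domain by boxes of $n_2$-cubes, adding one layer at a time in each coordinate direction in turn. Let $\mathcal R_{n_2}$ be the largest of these boxes that contains only good $n_2$-cubes. It is empty if $I_0$ is bad.

\begin{Prop}\label{prop:contact}
For $0\le i\le n_2$, a given $i$-cube of cells is a contact with probability at most $\beta^{-2^i/30}$.
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm1} given Proposition~\ref{prop:contact}]
The cube $I_0$ contains no obstacle. By Lemmas~\ref{lem:geo}(d) and~\ref{lem:regular}, it is bad with probability at most $(C/\beta)^{2^{n_2}}$. If $I_0$ is good and $\mathcal R_{n_2}$ is not the whole torus, there is an $n_2$-contact. This has probability at most $L^3\beta^{-(\log L)/30}$. So with probability tending to one as $L\to\infty$, $\mathcal R_{n_2}$ is the whole torus. By Lemma~\ref{lem:geo}(b) and Proposition~\ref{prop:contact}, any given cell then fails to be reached with probability at most $C\beta^{-1/30}$.

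Let $z$ be a tile in a reached cell. All but $C\ell^2$ of the particles in $z$ at time zero traverse the block $(z,0)$. This block is not an obstacle, so at most $C\ell^2+k$ of them lie in $D$. On the event that the cell is not reached we use Cauchy--Schwarz and $\E N_z^2\le C\ell^6$, which follows from \eqref{eq:moment}. The expected density of particles in $D$ is thus at most $C/\ell+C\beta^{-1/60}$.

The remaining particles lie on at most $|B|$ cycles, and $\E|B|\le C_\beta(\log L)^{3\log_2K}$ by Lemma~\ref{lem:density}. Hence $\rho_{\le n}\le C/\ell+nL^{-3}\E|B|$, and the theorem follows with $\alpha=1+3\log_2K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contact}]
\emph{Step 1: witnesses.} By Lemma~\ref{lem:geo}(d), one of $C^{2^i}$ trees consists of $0$-contacts. Call a cell \emph{sound} if all cells within distance $4$ of it are regular. By Lemma~\ref{lem:regular}, the probability that at least half of the cells of some tree are unsound is at most $(C\beta^{-1/2})^{2^i}$. Otherwise we find a set $T$ of at least $2^{i-1}$ sound $0$-contacts in a tree.

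The \emph{zone} of $u\in T$ is the union of the cells within distance $3$ of $u$. Let $\mathcal A_u\ni u$ be the set of reached cells in the zone. Since $u$ is sound, an adjacent cell contains an obstacle for $D$. Walk from $u$ towards this obstacle along a straight row of patches. Let $I_u$ be the last patch before the first one that contains an obstacle in some round.

We call $(T,(\mathcal A_u,I_u)_{u\in T})$ a \emph{witness}. There are at most $(Cm^3)^{2^i}$ possible witnesses. It therefore suffices to show that a fixed witness occurs with probability at most $\beta^{-0.08|T|}$.

\emph{Step 2: the conditioned chain.} Fix a witness, condition on $\mathcal F$, and let $\Theta\subset X\setminus B$. For each $u\in T$ and each round $t$, apply Section~\ref{sec:scales} to the torus of tiles, with $n=n_1$. A tile $z$ is now bad if $(z,t)$ is an obstacle for $\Theta$. The family $\mathcal R_{n_1}$ consists of the patches joined to $\mathcal A_u$ by a path of good patches in the zone. Let $\Omega_{u,t}$ be the resulting set of tiles, and let $\Omega^+_{u,t}$ be its union with all adjacent tiles. These sets decrease as $\Theta$ grows.

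An active block $(z,t)$ is \emph{frozen} if, for some $u\in T$, the tile $z$ lies in the zone of $u$ but not in $\Omega^+_{u,t}$. The other active blocks are \emph{free}. Let $\mathcal G_\Theta$ be generated by $\mathcal F$, the interchange processes of the frozen blocks, and the motion of the points of $\Theta$ in the other interchange processes.

The event $\{\pi\Theta=\Theta\}$ belongs to $\mathcal G_\Theta$. Given the motion of some points in an interchange process on a complete graph, the remaining points perform an interchange process among themselves, up to a known relabelling. So on this event, given $\mathcal G_\Theta$, the restriction of $\pi$ to $X\setminus\Theta$ is switched. From now on $P,\mathcal E,Z_A$ refer to this permutation. We have
\begin{equation}\label{eq:ellip}
P(x,y)\ge p/2\quad\text{if $x,y\notin\Theta$ are an entry and an exit of the same free block.}
\end{equation}
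From all points that are not entries of free blocks, the chain follows $\pi$.

Let $w_u(z)=2^{-s}$, where $s$ is the graph distance from the patch of $z$ to $I_u$. Let $\mathcal B_u$ be the set of active blocks $(z,t)$ with $z\in\Omega^+_{u,t}$ and $w_u(z)\ge2^{-m}$. For $h\ge0$ on $X\setminus\Theta$, let $\hat h_t(z)$ be its maximum over the entries and exits of $(z,t)$ outside $\Theta$, or zero if there are none. Put
\[
V_u(\Theta)=1+\sum_t\ \sum_{z\in\text{zone}\setminus\Omega_{u,t}}w_u(z),\qquad
\mathcal M_u(h)=\sum_t\max_{z\in\Omega^+_{u,t}}\hat h_t(z)^2 .
\]
Let $1-\phi_u(x)$ be the probability that the chain from $x$ traverses $M$ blocks $(z,t)$ with $z\in\Omega_{u,t}^+$, within $J/2$ steps and before leaving the zone. We call $\Theta$ \emph{admissible} if $\pi\Theta=\Theta$ and
\begin{align}
\sum_{u\in T}\mathcal M_u(h)&\le p^{-2}\mathcal E(h)&&\text{for all $h\ge0$ vanishing on $B$,}\label{eq:H}\\
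\sum_{(z,t)\in\mathcal B_u}w_u(z)\sum_{\text{entries }x\notin\Theta}\phi_u(x)&\le p^{-2}\frac M\beta V_u(\Theta)&&\text{for all }u\in T.\label{eq:X}
\end{align}

A \emph{marking} is a set $S=\bigcup_{u\in T}S_u$ disjoint from $\Theta\cup B$, where $S_u$ consists of $k$ entries of one block $(z_u,t_u)\in\mathcal B_u$. Put
\[
F(S,\Theta)=\prod_{u\in T}\frac{w_u(z_u)}{V_u(\Theta)}
\]
if $\Theta$ is admissible and $S$ is a marking, and $F(S,\Theta)=0$ otherwise. This is $\mathcal G_\Theta$-measurable. We shall show that
\[
\mathcal Y=\sum_{S\subset D}F(S,D_{B\cup S})
\]
has a small mean but is comparatively large when the witness occurs.

\emph{Step 3: the mean of $\mathcal Y$.} Lemma~\ref{lem:switch}(ii) with $A=B\cup S$ gives
\begin{equation}\label{eq:mean}
\E\mathcal Y\le\E\sum_\Theta\sum_SF(S,\Theta)\,Z_{B\cup S}\prod_{x\in S}q_x,\qquad\text{while}\qquad
\E\sum_\Theta\1_{\{\pi\Theta=\Theta\}}Z_B=1 .
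\end{equation}
The second identity just sums the probabilities of the events $\{D=\Theta\}$.

Let $\Theta$ be admissible and $S$ a marking. Remove the marks one at a time. The hitting probability of a single mark has $\mathcal M_u\ge1$ for the corresponding $u$, so its energy is at least $p^2$ by \eqref{eq:H}. By Lemma~\ref{lem:switch}(iii),
\[
Z_{B\cup S}\le p^{-2k|T|}Z_B .
\]

Next let $h$ be the probability of hitting $S$ before $B$, so that $\mathcal E(h)\le k|T|$. Put $\eta_u=(512\mathcal M_u(h)/M)^{1/2}$. From $x\in S_u$, the chain cannot return to $S_u$ in fewer than $J$ steps, and it cannot reach other marks without leaving the zone. If it traverses $M$ blocks as in the definition of $\phi_u$, these lie in at least $M/512$ different rounds. At the exit of one of them, therefore, $h\le\eta_u$. The strong Markov property gives $q_x\le\phi_u(x)+\eta_u$.

By \eqref{eq:H}, the average of $\eta_u$ over $T$ is at most $\eta:=(512kp^{-2}/M)^{1/2}=\beta^{-0.005+o(1)}$. The inequality of arithmetic and geometric means yields
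\[
\prod_{x\in S}q_x\le\prod_u(1+\eta_u/\eta)^k\prod_{x\in S_u}(\phi_u(x)+\eta)
\le\prod_u4^k\Big(\eta^k+\sum_{x\in S_u}\phi_u(x)\Big).
\]
The sum over markings now factorizes. There are at most $\beta^3$ blocks in $\mathcal B_u$, each with at most $C_1\ell^3$ entries. By \eqref{eq:X}, each $u$ contributes at most $\beta^{o(1)}(\beta^3\eta^k+M/\beta)$. Thus \eqref{eq:mean} gives
\begin{equation}\label{eq:upper}
\E\mathcal Y\le\beta^{(-0.99+o(1))|T|}.
\end{equation}

In the remaining steps we assume that the witness occurs. Steps 4 and 5 show that then every $\Theta\subset D$ with $\pi\Theta=\Theta$ is admissible.

\emph{Step 4: proof of \eqref{eq:H}.} Let $\mathcal D_t$ be the sum of $(\hat h_t(z)-\hat h_t(z'))^2$ over adjacent tiles in regular cells whose blocks are free and are not both obstacles for $\Theta$. By \eqref{eq:shared}, two such blocks are traversed by a common trajectory outside $\Theta$. Together with \eqref{eq:ellip}, this joins the points where the two maxima are attained by a bounded number of transitions of probability at least $p/2$. These transitions lie near $z$ in round $t$. Hence
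\begin{equation}\label{eq:Dt}
\sum_t\mathcal D_t\le Cp^{-1}\mathcal E(h).
\end{equation}

Fix $t$. Reached cells are regular and contain no obstacle. Their blocks are free, because the cells of $\mathcal A_u$ are contained in $\Omega_{u,t}$. For a reached cell $u'$, let $f(u')$ be the value of $\hat h_t$ at a corner tile. By \eqref{eq:res}, the Dirichlet sum of $f$ over adjacent reached cells is at most $C\mathcal D_t$.

We apply Lemma~\ref{lem:geo}(a) to the cells. Since $h$ vanishes on $B$, we have $f_{I_0}=0$. By \eqref{eq:res} in the box $\mathcal R_{n_2}$, it follows that $f_I^2\le C8^{-n_2}\mathcal D_t$ for $I\in\mathcal R_{n_2}$. A ball of radius $10K^s$ contains at most $2^s$ cells of $T$, so
\[
\sum_{u\in T}\sum_{u'\in\mathcal A_u}f(u')^2\le C\Big(2^{n_2}8^{-n_2}+\sum_s2^s4^{-s}\Big)\mathcal D_t\le C\mathcal D_t .
\]

We next apply Lemma~\ref{lem:geo}(a) to the tiles. Every patch of $\mathcal R_{n_1}$ is joined to a cell of $\mathcal A_u$ by at most $(7m)^3$ reached patches, and inside that cell \eqref{eq:res} applies. A tile of $\Omega^+_{u,t}$ needs at most one further edge. Hence
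\[
\max_{\Omega_{u,t}^+}\hat h_t^2\le C\sum_{u'\in\mathcal A_u}f(u')^2+Cm^3\mathcal D_{t,u},
\]
where $\mathcal D_{t,u}$ is the part of $\mathcal D_t$ within $4$ cells of $u$. These parts are disjoint. Summing over $u$ and $t$ and using \eqref{eq:Dt} proves \eqref{eq:H}, since $Cm^3\le p^{-1}$.

\emph{Step 5: proof of \eqref{eq:X}.} Start the chain at an entry $x$ of a block in $\mathcal B_u$. Run it until it has made $J/2$ steps or traversed $M$ free blocks. Between free blocks it follows true trajectories. By (R4) it moves at most $M(\beta^{0.51}+C\ell)$, which is less than the side of a patch. So it stays well inside the zone, and $w_u$ changes by a bounded factor. In particular, $\phi_u(x)$ is the probability of traversing fewer than $M$ free blocks in $J/2$ steps.

On this event there are at least $c\beta/\ell^2$ disjoint groups of $\lceil\ell^2\rceil$ consecutive rounds in which the chain meets no free block. By (R3), each group contains a round without a fast leg. In that round the chain traverses the block of the tile in which it starts the round, and this block must be frozen.

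Let $\tilde w(y)=w_u(z)$ if $y$ is an entry of a frozen block $(z,t)$ in the zone, and $\tilde w(y)=0$ otherwise. Let $\mathbf E$ denote integration over the stationary chain $(X_n)_{n\in\Z}$, with counting measure as invariant measure. The left side of \eqref{eq:X} is at most
\[
\frac{C\ell^2}\beta\sum_{n\ge0}\mathbf E\big[\tilde w(X_n);\ X_0\text{ is a free entry, and at most $M$ of $X_0,\dots,X_n$ are}\big].
\]
Shift the $n$-th term by $n$ steps. For each path, at most $M$ values of $n$ then contribute. So the sum is at most $M\sum_y\tilde w(y)\le C_1\ell^3MV_u(\Theta)$. This proves \eqref{eq:X}.

\emph{Step 6: there are many markings.} In this step $\Omega_{u,t}$ and all obstacles refer to $\Theta=D$. Let $U_u$ be the sum of $w_u(z)$ over all obstacles $(z,t)$ with $z\in\Omega^+_{u,t}$. We claim that
\begin{equation}\label{eq:border}
V_u(D)-1\le CK^{1.7n_1}U_u .
\end{equation}
Fix $t$ and a tile $z\notin\Omega_{u,t}$ of the zone. If its patch is reached, then by Lemma~\ref{lem:geo}(b),(c) there is $s<n_1$ such that at least $K^{1.3s}/6$ obstacles in $\Omega^+_{u,t}$ lie within distance $CK^s$ of $z$. By double counting, the tiles with a given $s$ contribute at most $CK^{1.7s}U_u$ in total.

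If the patch of $z$ is not reached, follow a shortest path of patches to it from $I_u$, which is reached by construction. The first patch $I$ that is not reached is bad and adjacent to a contact. By Lemma~\ref{lem:geo}(c), at least $K^{1.3n_1}/6$ obstacles in $\Omega^+_{u,t}$ lie within a bounded number of patches of $I$. The tiles assigned to $I$ have total weight at most $CK^{3n_1}w_u(I)$, since the weight halves at each step beyond $I$. This proves \eqref{eq:border}.

A patch adjacent to $I_u$ contains an obstacle, so $V_u(D)-1\ge1/2$. The obstacles with $w_u<2^{-m}$ contribute at most $2^{-m}\beta^3$ to $U_u$, which is negligible. Hence the obstacles in $\mathcal B_u$ have total weight at least $c\beta^{-0.901}V_u(D)$.

For each $u$, choose one of these obstacles and $k$ of its entries in $D$. This gives a set $S\subset D$. Since $\Theta=D_{B\cup S}\subset D$, monotonicity shows that $S$ is a marking for $\Theta$ and that $V_u(\Theta)\le V_u(D)$. By Steps 4 and 5, $\Theta$ is admissible. Summing over the choices gives
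\[
\mathcal Y\ge(c\beta^{-0.901})^{|T|}.
\]
By \eqref{eq:upper} and Markov's inequality, the witness has probability at most $\beta^{(-0.089+o(1))|T|}$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

The conclusions about cycles follow from Theorem~\ref{thm1}. It remains to prove the two bounds on $\gamma$.

\begin{proof}[Proof of Theorem~\ref{thm2}\textup{(a)}]
Choose real $f,g\in C_c^\infty(\R^3)$ with $\int f=0$, $\int g\ne0$ and $\iint f(x)f(y)v(|x-y|)\ne0$. By Lemma~\ref{lem:density}, we can fix a cube $Q$ that contains the $r_0$-neighbourhoods of their supports and satisfies $\ip{N_Q}\ge2$. All moments of $N_Q$ are bounded, by \eqref{eq:moment}.

Let $N_+$ count the particles in $Q$ that are orthogonal to $\1_Q$, and let $P_0=\1_{\{N_+=0\}}$. The kernel of $\gamma$ is nonnegative and translation invariant, so its top eigenfunction is constant. Hence $\ip{1-P_0}\le\ip{N_+}\le|Q|(\rho-\rho_0)$.

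The operator $\Xi=[H,a^*(g)^2a(f)^2]$ has mean zero. It acts in the Fock space over $Q$, commutes with $N_Q$, and $\Xi(N_Q+1)^{-3}$ is bounded. We have $a(f)P_0=0$ and
\[
[a(f),[H,a(f)]]=-\iint f(x)f(y)v(|x-y|)\,a_xa_y\,\d x\,\d y .
\]
Therefore $P_0\Xi P_0=c'N_Q(N_Q-1)P_0$ with a constant $c'\ne0$. By Cauchy--Schwarz,
\[
0=|\ip\Xi|\ge|c'|\ip{N_Q(N_Q-1)}-C\ip{1-P_0}^{1/2}\ge2|c'|-C(\rho-\rho_0)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}\textup{(b)}]
Around each $z\in10\Z^3$, call the open ball of radius $1$ a \emph{well} and the open ball of radius $2$ a \emph{room}. Let $\square_z$ be the cube of side $10$ centred at $z$. Put $v=U\1_{[0,4]}$. Let $W=-\pi^2-1$ in the wells and $W=W_0\ge0$ elsewhere. Each well has Dirichlet ground state energy $-1$, so Assumption~\ref{ass} holds.

Let $Z_n$ be the $n$-particle Dirichlet partition function of a room. For $\beta\ge1$ we have $Z_1\ge\e^\beta$ and $Z_n\le\exp(C\beta n-\beta Un(n-1)/2)$. We fix $U$, independently of $W_0$, so that $\sum_{n\ne1}Z_n\le2$.

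Use slabs of duration $\tau\in[\tau_0,2\tau_0]$. Let $Y_z$ be the closed ball of radius $9$ about $z$ with all rooms removed. A site $(z,j)$ is a \emph{fault of the first kind} if a leg of slab $j$ meets $Y_z$. It is a \emph{fault of the second kind} if this does not happen and the room at $z$ does not contain exactly one particle. We claim that for any $\delta>0$ we can choose $\tau_0$ and $W_0$ so that $r$ specified faults of one kind in a slab give an operator with a majorant of Schatten $J$-norm at most $\delta^rZ^{1/J}$.

For the second kind, the operator is the semigroup with Dirichlet conditions on the sets $Y_z$, restricted to particle numbers different from one in the $r$ rooms. These rooms decouple from everything else. Comparing with one particle per room gives the bound $(2\e^{-\tau})^rZ^{1/J}$. This fixes $\tau_0$.

For the first kind, let $\nu(\omega)\le C|\omega|$ be the number of specified sets $Y_z$ that $\omega$ meets, and put $g=\eps^{-\nu}\1_{\{\nu\ge1\}}$. The indicator of the faults is at most $\eps^r\prod_\omega(1+g(\omega))$. A leg with $\nu\ge1$ reaches distance one from the wells. It then either spends time at least $s$ outside the wells or moves a unit distance within time $s$. The second event has bridge measure tending to zero as $s\to0$, uniformly in the endpoints. By Cauchy--Schwarz and \eqref{eq:sausage}, condition \eqref{eq:smallg} therefore holds once $W_0$ is large, given $\eps$ and $\tau_0$. Lemma~\ref{lem:legs} gives the bound $(\eps\e^{C\tau_0})^rZ^{1/J}$, with $C$ independent of $W_0$. Choosing first $\eps$ and then $W_0$ proves the claim.

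Now let $f,f'\ge0$ be normalized and supported in $\square_z$ and $\square_{z'}$, with $|z-z'|_\infty=10n>0$. We estimate $Z^{-1}\Tr[a^*(f)a(f')\e^{-\beta H}]$. Let $N'$ be the number of particles in the two cubes. On the part $N'>n$ we use $N'\le C\e^{-n/2}\e^{N(\varphi)}$, where $\varphi$ is a Lipschitz cutoff equal to one on both cubes. By H\"older's inequality, \eqref{eq:davies} and \eqref{eq:pressure}, this part is at most $C\e^{-n/2}$.

On the part $N'\le n$, the inserted operator has a nonnegative kernel and norm at most $n$. At time zero it moves one particle from $\square_{z'}$ to $\square_z$. Count also the four sites of these two cubes next to time zero as faults, and call space-time sites neighbours if they are at supremum distance one in the lattice of sites.

Consider the cluster of faults containing the two sites at $z$. Sum over this cluster the change of the particle number in the cube during the slab. A leg that changes cubes makes all the cubes it visits faults, so the sum is zero. On the other hand, the sum telescopes in time, and a site that is not a fault has exactly one particle at both ends. The jump at $z$ must therefore be cancelled by the jump at $z'$. So the cluster contains the sites at $z'$.

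Consequently there is a self-avoiding path of $n$ faults starting at $z$, at least $(n-4)/2$ of which are true faults of one kind. A union bound and H\"older's inequality show that this part is at most $2n\cdot52^n\delta^{(n-4)/2}\le C\e^{-n}$, for small $\delta$. Since the kernel of $\gamma$ is nonnegative, the bound extends to arbitrary normalized $f,f'$. For $z=z'$ we use Lemma~\ref{lem:density}(i). This proves the exponential decay, and Schur's test gives $\|\gamma\|\le C$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACK11} S.~Adams, A.~Collevecchio and W.~K\"onig, A variational formula for the free energy of an interacting many-particle system, \emph{Ann. Probab.} 39 (2011), 683--728.
\bibitem{AMV} S.~Adams, C.~Mukherjee and Q.~Vogel, Commutative diagram of the Gross--Pitaevskii approximation, arXiv:1911.09635.
\bibitem{AK13} G.~Alon and G.~Kozma, The probability of long cycles in interchange processes, \emph{Duke Math. J.} 162 (2013), 1567--1585.
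\bibitem{BDM} G.~Bellot, D.~Dereudre and M.~Ma\"ida, DLR equations for the superstable Bose gas at any temperature and activity, arXiv:2410.10225.
\bibitem{BL91} B.~Bollob\'as and I.~Leader, Edge-isoperimetric inequalities in the grid, \emph{Combinatorica} 11 (1991), 299--314.
\bibitem{BBL09} J.~Borcea, P.~Br\"and\'en and T.~M.~Liggett, Negative dependence and the geometry of polynomials, \emph{J. Amer. Math. Soc.} 22 (2009), 521--567.
\bibitem{D89} E.~B.~Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge University Press, 1989.
\bibitem{DSZ10} M.~Disertori, T.~Spencer and M.~R.~Zirnbauer, Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model, \emph{Comm. Math. Phys.} 300 (2010), 435--486.
\bibitem{ES} D.~Elboim and A.~Sly, Infinite cycles in the interchange process in five dimensions, arXiv:2211.17023.
\bibitem{F53} R.~P.~Feynman, Atomic theory of the $\lambda$ transition in helium, \emph{Phys. Rev.} 91 (1953), 1291--1301.
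\bibitem{G71} J.~Ginibre, Some applications of functional integration in statistical mechanics, in \emph{Statistical Mechanics and Quantum Field Theory} (Les Houches 1970), Gordon and Breach, 1971.
\bibitem{K26} W.~K\"onig, The free energy of the interacting Bose gas: a variational description with loops and interlacements, arXiv:2604.14318.
\bibitem{O26} OpenAI, Bose--Einstein condensation at positive temperature in the dilute hard-sphere gas, preprint, github.com/openai/math, 2026.
\bibitem{PO56} O.~Penrose and L.~Onsager, Bose--Einstein condensation and liquid helium, \emph{Phys. Rev.} 104 (1956), 576--584.
\bibitem{QT23} A.~Quitmann and L.~Taggi, Macroscopic loops in the Bose gas, Spin O(N) and related models, arXiv:2201.04047.
\bibitem{R15} B.~R\'ath, A short proof of the phase transition for the vacant set of random interlacements, \emph{Electron. Commun. Probab.} 20 (2015).
\bibitem{S93} A.~S\"ut\H o, Percolation transition in the Bose gas, \emph{J. Phys. A} 26 (1993), 4689--4710; II, \emph{J. Phys. A} 35 (2002), 6995--7002.
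\bibitem{S23} A.~S\"ut\H o, Bose--Einstein condensation of interacting bosons: a two-step proof, arXiv:2305.18959.
\bibitem{U01} D.~Ueltschi, Geometric and probabilistic aspects of boson lattice models, arXiv:math-ph/0103002.
\bibitem{U06} D.~Ueltschi, Feynman cycles in the Bose gas, \emph{J. Math. Phys.} 47 (2006), 123303.
\bibitem{V} Q.~Vogel, Emergence of interlacements from the finite volume Bose soup, arXiv:2011.02760.
\end{thebibliography}

\end{document}
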